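\documentclass[12pt,letterpaper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\skmod}{\operatorname{SkMod}}
\newcommand{\skalg}{\operatorname{SkAlg}}
\newcommand{\intskmod}{\operatorname{SkMod}^{\mathrm{int}}}
\newcommand{\intskalg}{\operatorname{SkAlg}^{\mathrm{int}}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\cO}{\mathcal{O}}
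\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title{Holonomicity of skein modules by counting dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Jordan and Romaidis that the internal skein module of a 3-manifold is finitely generated and holonomic over the internal skein algebra of its boundary. A single encircling identity gives both an upper bound on the growth of the skein module and a matching Bernstein inequality. The proof applies to every connected reductive group and every quantum parameter which is not a root of unity.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group and $M$ a compact oriented 3-manifold. The skein module $\skmod_G(M)$ is spanned by ribbon graphs in $M$ coloured by representations of the quantum group, subject to the Reshetikhin--Turaev relations. The skein algebra of $\partial M$ acts on it by inserting graphs in a collar. There is also an \emph{internal} skein module, in which graphs may end on one marked disc, or \emph{gate}, in each boundary component.

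Jordan and Romaidis \cite{JR} proved that the internal skein module is finitely generated and holonomic when $q$ is generic and $G$ is $\C^\times$, $\SL_2$ or $\GL_2$. We show that this follows from two dimension counts, carried out directly on skeins.

\subsection{Results}

Throughout, $q$ is not a root of unity. The first statement concerns ordinary skein modules.

\begin{theorem}[Proved as Corollary \ref{cor:ordinary}]\label{thm:intro-ordinary}
Write $\partial M=-\Sigma_{\mathrm{in}}\cup\Sigma_{\mathrm{out}}$, where either surface may be empty. Then $\skmod_G(M)$ has finite length, and so is finitely generated, over $\skalg_G(\Sigma_{\mathrm{in}})\otimes\skalg_G(\Sigma_{\mathrm{out}})^{\mathrm{op}}$.
\end{theorem}

It is a formal consequence of the main theorem, in which a star indicates one gate for each boundary component.

\begin{theorem}[Proved as Theorem \ref{thm:main}]\label{thm:intro-main}
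The $\intskalg_G(\Sigma^*_{\mathrm{in}})$-$\intskalg_G(\Sigma^*_{\mathrm{out}})$-bimodule $\intskmod_G(M^*)$ is finitely generated and holonomic. As an equivariant bimodule it has finite length.
\end{theorem}

These statements contain Theorems 1.1 and 1.2 of \cite{JR}. They also prove Conjecture 1 of that paper, which asks for all $q$ that are not roots of unity. Its Conjecture 2, a Bernstein inequality, follows from Proposition \ref{prop:bernstein}.

\paragraph{Holonomicity}
Let $g$ be the sum of the genera of the components of $\partial M$. As in \cite[\S5.2]{JR}, a non-zero finitely generated module is holonomic if its Gelfand--Kirillov dimension is $g\dim G$. For generic $q$ we also verify the geometric form of the condition, that the support at $q=1$ is Lagrangian (Proposition \ref{prop:support}).

\paragraph{Related work}
Finiteness for closed manifolds was conjectured by Witten. It was studied by Gunningham, Jordan and Safronov \cite{GJS} through $\hbar$-adic deformation quantization, and internal skein modules were introduced there. Finite generation over the boundary was conjectured by Detcherry \cite{Det}. To our knowledge \cite{JR} contains the only previous proof of finite generation and holonomicity for all $M$, and the extension to general $G$ is stated as an expectation in \cite{CJR}. That proof follows Sabbah \cite{Sab}. It uses presentations of algebras of $q$-difference operators, Koszul resolutions, four Ore localisations and an analogue of Kashiwara's theorem. We use none of these.

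The work closest to ours in method is that of Belletti \cite{Bel}, which builds on Belletti--Detcherry \cite{BD}. For $G=\SL_2$ and $q$ not a root of unity, he bounds the dimension of the skein module of a closed manifold. He constructs ``vacuum operators'' of linear degree from interpolation polynomials in meridians, and uses them to produce many independent skeins in a handlebody. Our upper bound (Lemmas \ref{lem:projector} and \ref{lem:cut}, and Section \ref{subsec:upper}) is a version of this argument with gates and for arbitrary $G$. A higher rank extension of his finiteness result is announced in \cite{Bel}. For manifolds with boundary, \cite{BD,Bel} treat the skein module localised at a pants decomposition, and do not obtain finite generation or holonomicity. What we add is the sharp growth exponent for the internal module, and a matching lower bound valid for every equivariant module.

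\subsection{Methodology}

We filter skeins by the size of the colours which cross a system of discs. The matrix coefficients of size at most $n$ form a space $\cO_{\le n}$ of dimension about $n^{\dim G}$.

\paragraph{Encircling}
There is a combination $z_n$ of colours of size $O(n)$ such that a loop coloured by $z_n$ kills every non-trivial simple strand of size at most $n$ passing through it. It is a finite substitute for the Kirby colour \cite{Lic}, whose killing property also underlies the Yang--Mills measure \cite{BFK}. Around two parallel arcs with states $f,f'\in\cO_{\le n}$, the loop $z_{2n}$ erases both arcs and leaves a non-degenerate pairing $\langle f,f'\rangle$.

\paragraph{The upper bound}
Applied to the core of a 2-handle, this identity shows that attaching the handle divides the growth of the skein module by $n^{\dim G}$. As in \cite{JR}, we keep a gate on every boundary component. Separating and non-separating handles are then treated by the same argument. The Euler characteristic gives growth $O(n^{g\dim G})$.

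\paragraph{The lower bound}
Applied to the meridian discs of $\Sigma^*\times I$, the same identity reduces any non-zero element of the internal skein algebra to a non-zero scalar. A meridian passes once above and once below the skein, so it acts through left and right multiplications. This is the input needed for Joseph's proof of Bernstein's inequality \cite[Thm.~9.4.2]{Cou}, in the form abstracted in \cite{Bav,AHJ}. Comparing the two bounds gives finite length, as in Bernstein's work \cite{Ber}.

\subsection{Further directions}

The method of \cite{JR} also controls the higher derived functors of a handle attachment. We prove nothing about these, and it would be interesting to reach them by counting. Our constants do not depend on $q$, so the length in Theorem \ref{thm:intro-main} is bounded uniformly in $q$. We do not know whether it is constant.

\subsection{Outline}

Section \ref{sec:background} fixes definitions and states the results that we quote. Section \ref{sec:filtrations} introduces the filtrations, and Section \ref{sec:encircling} proves the encircling identity. Section \ref{sec:main} contains the two counts and the proof of the main theorem.

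\section{Background}\label{sec:background}

\noindent\textbf{Conventions:}
\begin{itemize}
\item $X$ is the weight lattice of $G$, $W$ is the Weyl group and $\rho$ is the half-sum of the positive roots. We fix the positive definite $W$-invariant rational form $(\,,\,)$ on $X$ used to define the quantum group, with norm $\|\cdot\|$, and an integer $\delta\ge1$ with $\delta(X,X)\subset\mathbb Z$.
\item The ground field $k$ has characteristic zero, and $t=q^{1/\delta}\in k^\times$ is not a root of unity. We call $q$ \textbf{generic} if $k=\C(t)$. For $\C^\times$, $\SL_2$ and $\GL_2$ one may take $\delta=2$.
\item $C$ denotes a positive integer which depends only on $G$ and on fixed topological choices. Its value may change between occurrences. Estimates are stated for $m,n\ge1$.
\end{itemize}

\subsection{Quantum groups}

Let $\mathcal A$ be the ribbon category of finite-dimensional $X$-graded representations of $U_q\mathfrak g$. We quote two standard facts, see \cite{APW,Jan} and \cite[\S3.3]{BK}.
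\begin{enumerate}
\item[(Q1)] $\mathcal A$ is semisimple. Its simple objects $V_\lambda$ are indexed by dominant weights, are absolutely simple, and have the classical characters $\chi_\lambda\in k[X]^W$.
\item[(Q2)] A suitably oriented zero-framed meridian coloured $V_\mu$ acts on a strand coloured $V_\lambda$ by the scalar $\chi_\mu(\lambda+\rho)$. Here $k[X]$ is evaluated on $X+\rho$ by $e^\nu(\xi)=q^{2(\nu,\xi)}$.
\end{enumerate}
The ribbon structure of the Kauffman bracket changes (Q2) by a sign depending only on $\mu$. This can be absorbed in the coefficients of Lemma \ref{lem:projector}.

The \textbf{size} $|U|$ of an object is the largest norm of one of its weights. Thus $|V_\lambda|=|V_\lambda^*|=\|\lambda\|$ and $|U\otimes U'|\le|U|+|U'|$. Put
\[
\cO_\lambda=V_\lambda^*\otimes V_\lambda,\qquad \cO=\bigoplus_\lambda\cO_\lambda,\qquad \cO_{\le n}=\bigoplus_{\|\lambda\|\le n}\cO_\lambda,\qquad p(n)=\dim\cO_{\le n}.
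\]
We use $\cO$ only as a vector space. Since $\dim G$ is the rank plus twice the number of positive roots, Weyl's dimension formula gives
\begin{equation}\label{eq:p}
C^{-1}n^{\dim G}\le p(n)\le Cn^{\dim G}.
\end{equation}

\subsection{Skein theory with gates}

We use the definitions of \cite{GJS,JR}, written in terms of states as in \cite{CL,Hai}, and drop $G$ from the notation.

A \textbf{gate} of a compact oriented 3-manifold $Y$ is an embedded square $\tau\times I\subset\partial Y$, where $\tau$ is an interval. Ribbons may end on its vertical midline, where they are ordered by height. Suppose that $Y$ has $r$ disjoint gates. For $U=U_1\boxtimes\dots\boxtimes U_r$, let $\skmod(Y;U)$ be the skein module of graphs whose ends on the $i$-th gate have total colour $U_i$. The internal skein module is
\[
\intskmod(Y)=\bigoplus_{U\text{ simple}}\skmod(Y;U)\otimes U .
\]
It is a representation of $r$ copies of the quantum group, with invariants $\skmod(Y)$. We call its subrepresentations \textbf{subobjects}. It is spanned by \textbf{stated skeins} $(\Gamma,v)$, where $\Gamma$ has ends $U$, not necessarily simple, and $v\in U$. Any part of a graph lying in a collar of the gates evaluates to a morphism $\phi$, and can be absorbed in the state:
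\begin{equation}\label{eq:absorb}
(\Gamma\circ\phi,v)=(\Gamma,\phi(v)).
\end{equation}

Let $S\subset\partial Y$ be the complement of the open gates. Glue $S\times I$ to $Y$ along $S\times\{0\}$, and extend each gate by the square lying over its top side. The result is again $Y$. A stated skein in $S\times I$ therefore acts on $\intskmod(Y)$, by union of graphs and tensor product of states. We need two kinds of such operators, both with the surface framing.
\begin{itemize}
\item A simple closed curve $\alpha\subset S$ and a linear combination $z$ of colours give an operator $\alpha(z)$.
\item An \textbf{arc} is an oriented simple path $\beta\subset S$ with both ends on top sides of gates. For $f\in\cO_\lambda$, the operator $\beta(f)$ adds $\beta$ with colour $V_\lambda$ and state $f$. If both ends lie on one gate, we put the initial end above the final one. We extend linearly to $f\in\cO$.
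\end{itemize}

From now on $M$ has one gate on each component of $\Sigma=\partial M$, the complement of the gates is $\Sigma^*$, and $g$ is the sum of the genera of the components of $\Sigma$. We write
\[
\A=\intskalg(\Sigma^*)=\intskmod(\Sigma^*\times I),\qquad N=\intskmod(M).
\]
Stacking makes $\A$ an algebra, with $a$ above $a'$ in the product $aa'$. It also makes $N$ an \textbf{equivariant} $\A$-module, meaning that the action map is a morphism of representations. When $\Sigma$ is divided into incoming and outgoing parts, this left module is the bimodule of Theorem \ref{thm:intro-main}. Passing between the two descriptions only inserts a braiding, so it does not change the product of two subobjects.

\subsection{Holonomic modules}\label{subsec:holonomic}

The algebra $\A$ is finitely generated (Lemma \ref{lem:standard}). Let $E\ni1$ be a finite-dimensional generating subspace, and let $L$ be a module generated by a finite-dimensional subspace $L_0$. The Gelfand--Kirillov dimension of $L$ is $\limsup_n\log\dim(E^nL_0)/\log n$.

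\begin{definition}
A finitely generated $\A$-module is \textbf{holonomic} if it is zero or has Gelfand--Kirillov dimension $g\dim G$.
\end{definition}

The rest of this subsection is used only in Proposition \ref{prop:support}. Let $q$ be generic, and put $\hbar=t-1$ and $R=\C[t]_{(\hbar)}$. The objects of $\mathcal A$ have $R$-forms on which the braiding reduces to the flip modulo $\hbar$. The algebra $\A$ has a corresponding flat $R$-form with $\A_R/\hbar\A_R=\C[G^{2g}]$, in which arcs reduce to matrix coefficients of holonomies \cite{BZBJ,GJS}. The induced Poisson structure is symplectic on an open set containing the locus $X_1\subset G^{2g}$ where all boundary holonomies are trivial \cite{GaJS}.

A \textbf{lattice} in $L$ is a finitely generated $\A_R$-submodule $L_R$ which spans $L$ over $k$. Its \textbf{singular support} is the support of $L_R/\hbar L_R$ in $G^{2g}$. Gabber's theorem \cite{Gab} says that this support is coisotropic. As usual, the empty set counts as Lagrangian.

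\section{Filtrations on internal skein modules and algebras}\label{sec:filtrations}

\subsection{Handlebodies}

Let $H$ be a disjoint union of handlebodies with $r$ gates, at least one on each component. Choose disjoint properly embedded discs $D_1,\dots,D_d$, away from the gates, which cut $H$ into balls with one gate each. Then $d=r-\chi(H)$.

\begin{definition}
Let $F_n\intskmod(H)$ be the span of the stated skeins which cross each $D_i$ transversally, in strands whose sizes add up to at most $n$.
\end{definition}

This is an exhaustive increasing filtration by subobjects.

\begin{lemma}\label{lem:handlebody}\leavevmode
\begin{enumerate}
\item We have $\dim F_n\intskmod(H)\le p(n)^d$.
\item Fix an arc or a closed curve in $\partial H$. Adding it with a colour of size at most $m$ maps $F_n$ into $F_{n+Cm}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By semisimplicity we may fuse the strands crossing $D_i$ into one strand coloured $V_{\lambda_i}$, with $\|\lambda_i\|\le n$. Each ball is a collar of its gate, so \eqref{eq:absorb} absorbs the rest of the graph. What remains is a fixed system of $d$ strands, the $i$-th running from $D_i$ straight to the gates on its two sides, with a state in $\bigotimes_i\cO_{\lambda_i}$. This proves (1). In (2), take for $C$ a bound on the number of times that the arc or curve crosses each $\partial D_i$.
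\end{proof}

\subsection{Internal skein algebras}

Present each component of $\Sigma^*$ as a disc with bands attached, with $\tau$ on the boundary of the disc. There are $2g$ bands in total. Let $c_i$ be the cocore of the $i$-th band, and let $b_1,\dots,b_{2g}$ be disjoint arcs such that $b_i$ runs once over the $i$-th band and over no other.

The discs $D_i=c_i\times I$ in the handlebody $\Sigma^*\times I$ define a filtration of $\A$, with $F_0\A=k$ and $F_m\A\cdot F_n\A\subset F_{m+n}\A$. By the proof of Lemma \ref{lem:handlebody}, the map
\begin{equation}\label{eq:b}
b\colon\cO_{\le n}^{\otimes2g}\longrightarrow F_n\A,\qquad f_1\otimes\dots\otimes f_{2g}\longmapsto b_1(f_1)\cdots b_{2g}(f_{2g})
\end{equation}
is surjective.

\begin{lemma}\label{lem:standard}
For large $c$, the space $E=F_c\A$ satisfies $E^n\subset F_{cn}\A$ and $F_n\A\subset E^{Cn}$.
\end{lemma}

\begin{proof}
The first inclusion is clear. Two parallel copies of $b_i$ coloured $V_\lambda$ and $V_\mu$ differ from one copy coloured $V_\lambda\otimes V_\mu$ only by a braid at the gate. Hence $b_i(\cO_{\lambda+\mu})\subset b_i(\cO_\lambda)b_i(\cO_\mu)$.

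Cover the dominant cone by finitely many cones, each spanned by linearly independent dominant weights. Taking integer parts of coordinates writes any dominant weight of norm at most $n$ as a sum of at most $Cn$ dominant weights of bounded norm. Now use \eqref{eq:b}.
\end{proof}

\begin{definition}
A \textbf{filtered module} is an equivariant $\A$-module $L$ with an exhaustive increasing filtration by finite-dimensional subobjects $F_nL$, $n\ge0$, such that $F_m\A\cdot F_nL\subset F_{m+n}L$.
\end{definition}

Equivariant subquotients of a filtered module are filtered. If $L$ is generated by a finite-dimensional subobject $L_0$, then the spaces $F_n\A\cdot L_0$ make it a filtered module. By Lemma \ref{lem:standard}, their growth exponent is the Gelfand--Kirillov dimension of $L$.

\section{Encircling operators}\label{sec:encircling}

We first construct the projector. The essential point is that its size is linear in $n$.

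\begin{lemma}\label{lem:projector}
There is a linear combination $z_n$ of colours of size at most $Cn$ with the following property. If $|U|\le n$, then a meridian coloured $z_n$ acts on a strand coloured $U$ as the projection onto $U^{\inv}$.
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_s$ be a basis of $X$, and put $x_i=q^{-2(\omega_i,\rho)}e^{\omega_i}$. For $\eta\in X$ we have $x_i(\rho+\eta)=t^{j_i}$, where $j_i=2\delta(\omega_i,\eta)\in\mathbb Z$. Choose $K$, independent of $n$, such that $|j_i|\le Kn$ whenever $\|\eta\|\le n+2\|\rho\|$. Since $t$ is not a root of unity, we may define
\[
P=\prod_{i=1}^s\ \prod_{0<|j|\le Kn}\frac{x_i-t^j}{1-t^j}\ \in k[X].
\]
For $\eta$ in this range, $P(\rho+\eta)$ is $1$ if $\eta=0$ and is $0$ otherwise.

Let $\lambda$ be dominant with $\|\lambda\|\le n$, and let $w\in W$. Then $\eta=w^{-1}(\lambda+\rho)-\rho$ lies in $X$ and in the above range. As $\lambda+\rho$ and $\rho$ are strictly dominant, $\eta=0$ only if $w=1$ and $\lambda=0$. So $\sum_wwP$ takes the value $\delta_{\lambda,0}$ at $\lambda+\rho$.

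This sum is $W$-invariant and involves only weights of norm at most $Cn$. By unitriangularity of characters it equals $\sum_{\|\mu\|\le Cn}a_\mu\chi_\mu$ for some $a_\mu\in k$. By (Q1) and (Q2), we may take $z_n=\sum a_\mu V_\mu$.
\end{proof}

The orientation of the meridian does not matter here, since $|U^*|=|U|$.

The next lemma is the identity on which both counts rest. Its non-degeneracy statement is a diagrammatic form of Schur orthogonality. Note that in a product $\beta(f)\beta(f')y$, the two copies of $\beta$ bound a vertical strip which is disjoint from $y$.

\begin{lemma}\label{lem:cut}
For each arc $\beta$ in $\partial Y$ there is a bilinear form $\langle\,,\,\rangle$ on $\cO$, non-degenerate on every $\cO_{\le n}$, with the following property. Let $y$ be a stated skein in $Y$, let $f,f'\in\cO_{\le n}$, and let $Y'\supset Y$ be a 3-manifold with the same gates. Suppose that a disc $D\subset Y'$ misses $y$ and meets the strip in a single segment, which is interior to $D$ and joins the two copies of $\beta$. Then in $\intskmod(Y')$ we have
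\[
(\partial D\text{ coloured }z_{2n})\ \cup\ \beta(f)\beta(f')y\;=\;\langle f,f'\rangle\,y ,
\]
where $\partial D$ is framed by $D$.
\end{lemma}

\begin{proof}
Let $f\in\cO_\lambda$ and $f'\in\cO_\mu$, and put $V=V_\lambda$. Shrink the loop inside $D$ to a meridian of the two strands. It acts as the projection of $V\otimes V_\mu$ onto its invariants. This projection is zero unless $V_\mu\cong V^*$, and in that case it is a non-zero multiple of a cap followed by a cup.

The two strands are thus cut and rejoined into two hairpins, which retract along the strip to its two vertical ends. There they evaluate to a scalar $\langle f,f'\rangle$ by \eqref{eq:absorb}, and $y$ is left unchanged.

Write $f\otimes f'\in(V^*\otimes V)\otimes(V\otimes V^*)$. One hairpin joins the first and third factors, and the other joins the second and fourth. Up to a non-zero scalar, the form is therefore
\[
(\ev\otimes\ev)\circ(1\otimes\sigma\otimes1).
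\]
Here $\sigma$ is the flip if $\beta$ joins two different gates. If both ends lie on one gate, then one hairpin lies in front of the other, and $\sigma$ is a single braiding or inverse braiding. In either case we can slide the crossing along a cap until it lies between the two factors of $f$. The form then becomes the nested duality pairing, preceded by an invertible map on the first argument. So it pairs $\cO_\lambda$ perfectly with $\cO_\mu$. Since $\|\mu\|=\|\lambda\|$, it is non-degenerate on $\cO_{\le n}$.
\end{proof}

Finally we express the meridians of $\Sigma^*\times I$ through the product of $\A$. Let $Z_{i,n}\colon\A\to\A$ be the operator which adds the curve $\partial D_i=\partial(c_i\times I)$ coloured by $z_{2n}$.

\begin{lemma}\label{lem:sandwich}
Every subobject $J\subset\A$ satisfies $Z_{i,n}(J)\subset F_{Cn}\A\cdot J\cdot F_{Cn}\A$, with $C$ independent of $J$.
\end{lemma}

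\begin{proof}
We may assume that $J$ is simple. Its elements are then of the form $(\Gamma,v)$ with $v\in J$, for one fixed $\Gamma\in\skmod(\Sigma^*\times I;J)$.

Slide the two ends of $c_i$ along $\partial\Sigma^*$ into $\tau$, without crossing its midpoint, and call the resulting arc $c$. This isotopes $\partial D_i$ to $\partial(c\times I)$ without crossing $\Gamma$. The new loop consists of a copy of $c$ above $\Gamma$, a copy of $c$ below $\Gamma$, and two vertical segments in the collar of the gate.

Colour the loop by $V_\mu$. Outside the collar, its union with $\Gamma$ is the product of $c$ coloured $V_\mu$, of $\Gamma$, and of $c$ coloured $V_\mu^*$. Inside the collar it is a tangle, which \eqref{eq:absorb} absorbs in the state. The result therefore lies in $c(\cO_{\le m})\cdot J\cdot c(\cO_{\le m})$ for any $m\ge\|\mu\|$. The colours in $z_{2n}$ have size at most $Cn$, and $c(\cO_{\le m})\subset F_{Cm}\A$ by Lemma \ref{lem:handlebody}(2).
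\end{proof}

\section{Holonomicity of skein modules}\label{sec:main}

\subsection{Attaching 2-handles}\label{subsec:upper}

Let $Y'$ be obtained from $Y$ by attaching a 2-handle along a curve $\alpha$ which avoids the gates. Every graph in $Y'$ can be pushed off the handle, so inclusion induces a surjection $\pi\colon\intskmod(Y)\to\intskmod(Y')$.

\begin{lemma}\label{lem:handle}
Let $\beta$ be an arc in $\partial Y$ which crosses $\alpha$ exactly once. If $y_1,\dots,y_l\in\intskmod(Y)$ have linearly independent images under $\pi$, then the map
\[
\cO_{\le n}^{\oplus l}\longrightarrow\intskmod(Y),\qquad(f_1,\dots,f_l)\longmapsto\sum_j\beta(f_j)\,\alpha(z_{2n})\,y_j
\]
is injective.
\end{lemma}

\begin{proof}
Let $f\in\cO_{\le n}$. In $\beta(f)\beta(f_j)\alpha(z_{2n})y_j$, the loop $\alpha$ lies above $y_j$ and below both copies of $\beta$. In $Y'$ it bounds a disc, made of the vertical annulus up to $\partial Y$ and the core of the handle. This disc misses $y_j$ and crosses the strip once. By Lemma \ref{lem:cut},
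\[
\pi\Big(\beta(f)\sum_j\beta(f_j)\,\alpha(z_{2n})\,y_j\Big)=\sum_j\langle f,f_j\rangle\,\pi(y_j).
\]
If $(f_1,\dots,f_l)$ is in the kernel, then $\langle f,f_j\rangle=0$ for all $f$ and $j$. Hence every $f_j$ is zero.
\end{proof}

\begin{proposition}\label{prop:upper}
The module $N$ can be made a filtered module with $\dim F_nN\le Cn^{g\dim G}$.
\end{proposition}

\begin{proof}
We may assume that $M$ has no closed component. Indeed, removing a ball and placing a gate on the new sphere changes neither $\A$ nor $g$, and $N$ is the submodule of invariants for the new gate.

Then $M$ is obtained from a disjoint union of handlebodies $H$ by attaching 2-handles along disjoint curves $\alpha_1,\dots,\alpha_u\subset\partial H$. Isotope the $r$ gates of $M$ into $\partial H$, away from the handles. Each component of $\partial H\setminus\bigcup\alpha_j$ is a component of $\partial M$ with some discs removed, so it contains a gate. Joining the two sides of $\alpha_i$ to gates by disjoint paths, we obtain an arc $\beta_i$ which crosses $\alpha_i$ once and misses the other $\alpha_j$.

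Let $N_i$ be the internal skein module of $H$ with the first $i$ handles attached. Give it the image of the filtration on $N_0=\intskmod(H)$. Both $\alpha_i$ and $\beta_i$ avoid the earlier handles, so their operators on $N_{i-1}$ are induced from those on $N_0$. By Lemmas \ref{lem:handlebody}(2) and \ref{lem:projector}, the operator $\beta_i(f)\alpha_i(z_{2n})$ maps $F_nN_{i-1}$ into $F_{Cn}N_{i-1}$ for $f\in\cO_{\le n}$. Apply Lemma \ref{lem:handle} to elements of $F_nN_{i-1}$ which lift a basis of $F_nN_i$. This gives
\[
p(n)\,\dim F_nN_i\le\dim F_{Cn}N_{i-1}.
\]
By \eqref{eq:p}, Lemma \ref{lem:handlebody}(1) and induction, $\dim F_nN_i\le Cn^{(d-i)\dim G}$. For $N=N_u$ this is the required bound, because
\[
d-u=r-\chi(H)-u=r-\chi(M)=r-\tfrac12\chi(\partial M)=g.
\]

Finally, each arc $b_j\subset\partial M$ can be isotoped off the 2-handles into $\partial H$. So \eqref{eq:b} and Lemma \ref{lem:handlebody}(2) give $F_m\A\cdot F_nN\subset F_{n+Cm}N$. Replacing $F_nN$ by $F_{Cn}N$ makes $N$ a filtered module and preserves the bound.
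\end{proof}

\subsection{Bernstein's inequality}

\begin{proposition}\label{prop:bernstein}
There is a constant $\kappa>0$, depending only on $G$ and $\Sigma$, such that every non-zero filtered module $L$ satisfies $\dim F_nL\ge\kappa n^{g\dim G}$ for all sufficiently large $n$.
\end{proposition}

\begin{proof}
Let $J_s=\{a\in\A\mid a\cdot F_sL=0\}$. This is a left ideal, and $J_{s+m}\cdot F_m\A\subset J_s$. It is also a subobject, being the kernel of the morphism $\A\to L\otimes(F_sL)^*$. By Lemma \ref{lem:sandwich} there is a constant $K$, independent of $L$, such that
\begin{equation}\label{eq:shift}
Z_{i,n}(J_{s+Kn})\subset J_s\qquad\text{for all }i,n,s.
\end{equation}

Fix $s$ with $F_sL\ne0$, so that $1\notin J_s$. We claim that no non-zero $x\in\cO_{\le n}^{\otimes2g}$ has $b(x)\in J_{s+2gKn}$. Suppose that one does. Write $x=\sum_jf_j\otimes x_j$ with $f_j\in\cO_{\le n}$, so that $b(x)=\sum_jb_1(f_j)b(x_j)$, where $b(x_j)$ involves only $b_2,\dots,b_{2g}$. By non-degeneracy there is $f\in\cO_{\le n}$ such that $x'=\sum_j\langle f,f_j\rangle x_j$ is non-zero. The skeins $b(x_j)$ miss $D_1$, so Lemma \ref{lem:cut} gives
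\[
Z_{1,n}\big(b_1(f)\,b(x)\big)=b(x').
\]
By \eqref{eq:shift}, $b(x')\in J_{s+(2g-1)Kn}$. Repeating this with $D_2,\dots,D_{2g}$ produces a non-zero scalar in $J_s$. This contradiction proves the claim.

The claim says that the action of $\A$ gives an injection
\[
\cO_{\le n}^{\otimes2g}\hookrightarrow\Hom_k\big(F_{s+2gKn}L,\ F_{s+(2gK+1)n}L\big).
\]
Hence $\dim F_{s+(2gK+1)n}L\ge p(n)^g$ for all $n$. The proposition follows from \eqref{eq:p}, since $s$ affects only how large $n$ must be.
\end{proof}

In particular, every non-zero finitely generated equivariant $\A$-module has Gelfand--Kirillov dimension at least $g\dim G$.

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:main}
The internal skein module $N=\intskmod(M)$ has finite length as an equivariant $\A$-module. It is finitely generated and holonomic.
\end{theorem}

\begin{proof}
Filter $N$ as in Proposition \ref{prop:upper}, and let $0=L_0\subsetneq L_1\subsetneq\dots\subsetneq L_l\subset N$ be a chain of equivariant submodules. Apply Proposition \ref{prop:bernstein} to the successive quotients with their induced filtrations. For large $n$ we obtain
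\[
l\kappa\,n^{g\dim G}\le\sum_{j=1}^l\dim F_n(L_j/L_{j-1})\le\dim F_nN\le Cn^{g\dim G}.
\]
Thus $l\le C/\kappa$, and $N$ has finite length.

In particular the chain of submodules $\A\cdot F_sN$ stabilises. So $N$ is generated by the finite-dimensional subobject $F_sN$ for some $s$. The spaces $F_n\A\cdot F_sN$ lie in $F_{n+s}N$, so their growth exponent is at most $g\dim G$. If $N\ne0$, it is at least $g\dim G$ by Proposition \ref{prop:bernstein}. By Lemma \ref{lem:standard}, this exponent is the Gelfand--Kirillov dimension of $N$.
\end{proof}

The same proof applies to any equivariant submodule of $N$. This covers the convention in which spherical boundary components carry no gate, since omitting such a gate amounts to taking invariants for it.

\begin{proposition}\label{prop:support}
If $q$ is generic, then $N$ has a lattice whose singular support is a Lagrangian subvariety of the symplectic locus of $G^{2g}$.
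\end{proposition}

\begin{proof}
Let $Q_R$ be an $R$-form of a generating subobject $F_sN$, and put $N_R=\A_RQ_R$. An arc parallel to a boundary circle of $\Sigma^*$ runs around a gate of $M$. It can be moved into the collar of that gate, where it acts on states through the double braiding. On $Q_R$ it therefore acts, modulo $\hbar$, as a contractible arc does. Hence the singular support lies in $X_1$, and so in the symplectic locus.

Elements of $N_R$ which are $\C$-linearly independent modulo $\hbar$ are linearly independent over $k$, because $R$ is a discrete valuation ring and $N_R$ is torsion-free. Lift a finite set of generators of $\C[G^{2g}]$ to $\A_R$. Monomials of degree at most $n$ in these lifts send $Q_R$ into $F_{Cn+s}N$. So the Hilbert function of $N_R/\hbar N_R$ is $O(n^{g\dim G})$, and the singular support has dimension at most $g\dim G$. By Gabber's theorem it is coisotropic, and hence it is Lagrangian.
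\end{proof}

\begin{corollary}\label{cor:ordinary}
The skein module $\skmod(M)$ has finite length over $\skalg(\partial M)$. In particular it is finitely generated, and it is finite-dimensional if $M$ is closed.
\end{corollary}

\begin{proof}
The algebra $\A^{\inv}=\skalg(\Sigma^*)$ acts on $N^{\inv}=\skmod(M)$ through $\skalg(\partial M)$. Let $Q\subset N^{\inv}$ be a $\skalg(\partial M)$-submodule. Taking invariants is exact, so the surjection $\A\otimes Q\to\A Q$ gives $(\A Q)^{\inv}=\A^{\inv}Q=Q$. Thus $Q\mapsto\A Q$ takes strictly increasing chains to strictly increasing chains of equivariant submodules of $N$. Their length is bounded by Theorem \ref{thm:main}.
\end{proof}

\end{document}
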